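\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Hpq}{\mathcal{H}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zb}{\bar Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}

\title{\bf The sharp Cwikel--Lieb--Rozenblum inequality on the Heisenberg group
with application to planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the best constant in the Cwikel--Lieb--Rozenblum inequality for the
sub-Laplacian on the first Heisenberg group. It is the constant required by a
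single bound state, also for matrix potentials and arbitrary magnetic fields.
As an application we obtain optimal bounds on the number of eigenvalues of
two-dimensional Schr\"odinger operators with a critical Hardy term, on all
simply connected and on all convex domains.
\end{abstract}

\section{Introduction}

For $d\geq3$ the number $\NN$ of negative eigenvalues of a Schr\"odinger operator
in $L^2(\R^d)$ obeys the Cwikel--Lieb--Rozenblum (CLR) inequality
\begin{equation}\label{clr}
\NN(-\Delta-V)\,\leq\,L_d\int_{\R^d}V_+^{d/2}\,dx\,,
\end{equation}
see \cite{C,L,R}. For one eigenvalue this is the Sobolev inequality, so the Sobolev
constant gives a lower bound on $L_d$. Lieb and Thirring \cite{LT} conjectured that
the best constants in spectral estimates of this kind come either from a single
bound state or from the semi-classical limit. For \eqref{clr} this was confirmed in
\cite{GGM} for radial potentials in dimension four, and disproved there for $d\geq7$.
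For eigenvalue moments of order $\gamma$, a single bound state is optimal if $d=1$ and
$\frac12\leq\gamma<\frac32$, \cite{HLT,RS,OA}, and if $d=2$ and $\gamma>0$ is small
enough, \cite{FI}.

In dimension two \eqref{clr} is false, since arbitrarily weak wells bind,
\cite{Si}. Kova\v{r}\'{\i}k, Vugalter and Weidl \cite{KVW} found a substitute in which
small eigenvalues are counted with a logarithmic weight. Bounds on the full counting
function with Orlicz norms or weighted norms of $V$ can be found in \cite{GN,Sh,FLa}.
These works do not identify optimal constants.

\vspace{0.15cm}

There are two natural settings in which a kinetic energy made of two vector fields
does admit a CLR bound. One is a planar domain with Dirichlet conditions. The other
is the Heisenberg group $\He$, whose sub-Laplacian $-\Delta_\He$ is the direct integral
of the two-dimensional Landau Hamiltonians over all field strengths. Here
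\begin{equation}\label{clrH}
\NN(-\Delta_\He-V)\,\leq\,L_\He\int_\He V_+^2\,d\xi
\end{equation}
follows from the general theory of Markov generators, \cite{LS,RoS}. The sharp Sobolev
inequality of Jerison and Lee \cite{JL} and the abstract estimate of \cite{FLS} give,
in the normalization used below,
$$
\frac1{4\pi^2}\,\leq\,L_\He\,\leq\,\frac e{4\pi^2}\,.
$$
Sharp bounds of semi-classical type are known for the Riesz means of the Dirichlet
sub-Laplacian, \cite{HL}, but they do not determine $L_\He$.

\vspace{0.15cm}

The purpose of this paper is to prove that $L_\He=1/(4\pi^2)$. In other words, no
potential binds $N$ states at a smaller cost than $N$ distant copies of the best
potential with one state. The analogous assertion is false on the Heisenberg groups
of dimension seven and higher, see Remark \ref{rem2}.

Given $N$ trial functions, we solve a nonlinear equation of Riccati type for an
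$N\times N$ matrix function, and at the same time we choose suitable linear
combinations of the trial functions. A sum of squares identity then shows that every
solution has energy at least $N$. The idea of completing a square with a matrix field
which acts on the index of the trial functions comes from the recent one-dimensional
work \cite{RS}, compare also \cite{OA}. For $N=1$ the integrated form of our identity
is the formula of Case and Yang \cite{CY} for the total $Q'$-curvature, combined with
the positivity of the CR Paneitz operator. The main difficulty is to solve the matrix
equation, which has critical growth and no evident maximum principle.

\vspace{0.15cm}

The next section contains the main result, Theorem \ref{main}, its version on the
sphere, and a corollary on the higher eigenvalues of the CR Yamabe operator. The proof,
which rests on three lemmata, occupies section \ref{proof}. In section
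\ref{applications} we return to dimension two and derive sharp CLR bounds on planar
domains.

\section{Main results}

We write $\xi=(z,t)\in\He=\C\times\R$ with $z=x+iy$, let $d\xi$ be the Lebesgue
measure, and put
$$
Y_1=\pd_x+2y\,\pd_t\,,\qquad Y_2=\pd_y-2x\,\pd_t\,,\qquad \Delta_\He=Y_1^2+Y_2^2\,.
$$
Let $A_1,A_2\in L^2_{loc}$ and $V\in L^2$ take values in the Hermitian $n\times n$
matrices. We assume that $V\geq0$; otherwise one replaces $V$ by $V_+$. Consider the form
\begin{equation}\label{form}
q_{A,V}[\psi]=\int_\He\Big(\sum_{a=1}^2|(Y_a+iA_a)\psi|^2-\langle\psi,V\psi\rangle\Big)
d\xi\quad\text{on}\quad C_0^\infty(\He,\C^n)\,.
\end{equation}
For a form $q$ defined on test functions, $\NN(q)$ denotes the maximal dimension of a
subspace on which $q$ is negative definite. By the variational principle, this is the
number of negative eigenvalues of the corresponding operator. For a matrix, $|\cdot|$
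is the Hilbert--Schmidt norm.

\begin{Theorem}\label{main}
For all $n$, $A$ and $V$ as above,
\begin{equation}\label{sharp}
\NN(q_{A,V})\,\leq\,\frac1{4\pi^2}\int_\He\tr V^2\,d\xi\,.
\end{equation}
The constant is optimal, already for $n=1$ and $A=0$.
\end{Theorem}

\begin{Remark}\label{rem1}
Optimality is seen from the Jerison--Lee function
\begin{equation}\label{bubble}
u(z,t)=\big((1+|z|^2)^2+t^2\big)^{-1/2},\qquad -\Delta_\He u=4u^3,\qquad
\int_\He u^4\,d\xi=\frac{\pi^2}4\,.
\end{equation}
The potential $4u^2$ has $\int(4u^2)^2=4\pi^2$, and $(1+\eps)4u^2$ produces a negative
eigenvalue for every $\eps>0$. Taking disjointly supported translates of a truncation,
we see that \eqref{sharp} is sharp for every prescribed number of eigenvalues.
\end{Remark}

Theorem \ref{main} will be deduced from its counterpart on the sphere
$\Sp=\{\zeta\in\C^2:|\zeta|=1\}$, equipped with the uniform probability measure
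$\sigma$. Let
$$
Z=\bar\zeta_2\,\pd_{\zeta_1}-\bar\zeta_1\,\pd_{\zeta_2}\,,\qquad X_1=Z+\Zb\,,\qquad
X_2=i(Z-\Zb)\,,\qquad \Delta_b=X_1^2+X_2^2\,.
$$
Up to a constant factor, $1-\Delta_b$ is the CR Yamabe operator of $\Sp$.

\begin{Theorem}\label{sphere}
Let $A_1,A_2,V\in L^2(\Sp)$ take values in the Hermitian $n\times n$ matrices. If
\begin{equation}\label{nonpos}
\int_\Sp\Big(\sum_{a=1}^2|(X_a+iA_a)f|^2+|f|^2-\langle f,Vf\rangle\Big)d\sigma\,\leq\,0
\end{equation}
for all $f$ in an $N$-dimensional subspace of $C^\infty(\Sp,\C^n)$, then
$N\leq\int_\Sp\tr V^2\,d\sigma$.
\end{Theorem}

\begin{Remark}\label{rem2}
The dimension matters. On the sphere in $\C^{\nu+1}$ the CR Yamabe operator has the
eigenvalues $(2p+\nu)(2q+\nu)$, $p,q\geq0$, and the sharp one-state bound is attained at
$V=\nu^2$, \cite{JL}. A constant potential slightly above $\nu(\nu+2)$ binds $2\nu+3$
states, while the one-state constant would allow only $(1+2/\nu)^{\nu+1}$. For
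$\nu\geq3$ this number is less than $8$. Hence the analog of Theorem \ref{main} fails
on the Heisenberg groups of dimension $2\nu+1\geq7$. We do not know what happens for
$\nu=2$.
\end{Remark}

For a smooth function $w>0$ on $\Sp$ let $\mu_1(w)\leq\mu_2(w)\leq\dots$ be the
eigenvalues of $(1-\Delta_b)f=\mu wf$. They are the eigenvalues of the CR Yamabe
operator of the contact form obtained by multiplying the standard one by $w$. The
normalized volume of this contact form is $\|w\|_2^2$.

\begin{Corollary}\label{corol}
For every $k\geq1$ we have $\ \inf_w\,\mu_k(w)\,\|w\|_2=\sqrt k$.
\end{Corollary}

\begin{proof}
The lower bound is Theorem \ref{sphere} with $V=\mu_k(w)w$. For the upper bound we
transplant the truncated translates from Remark \ref{rem1} to $\Sp$, using
\eqref{cayley} below. This gives $k$ disjointly supported smooth real functions with
$\|f_j\|_4=1$ and $\langle f_j,(1-\Delta_b)f_j\rangle\leq1+\eps$. For
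$w=\eps+\sum_jf_j^2$ we get $\mu_k(w)\leq1+\eps$ and $\|w\|_2\leq\sqrt k+\eps$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sphere}}\label{proof}

Unless stated otherwise, integrals are taken over $\Sp$ with respect to $\sigma$. We
write $\nabla=(X_1,X_2)$ and $T=i(\zeta\cdot\pd_\zeta-\bar\zeta\cdot\pd_{\bar\zeta})$.
The fields $X_1,X_2,T$ preserve $\sigma$. Let $\Hpq_{p,q}$ be the space of spherical
harmonics of bidegree $(p,q)$. The field $Z$ maps $\Hpq_{p,q}$ to $\Hpq_{p-1,q+1}$ and
vanishes on $\Hpq_{0,q}$, and
\begin{equation}\label{eigen}
\Zb Z=-p(q+1)\,,\qquad Z\Zb=-q(p+1)\,,\qquad T=i(p-q)\qquad\text{on }\Hpq_{p,q}\,,
\end{equation}
see \cite{F}. Since $\Delta_b=2(\Zb Z+Z\Zb)$, it follows that
\begin{equation}\label{comm}
\Zb Z=\tfrac14\Delta_b+\tfrac i2T\,,\qquad \Zb Z^2=Z\,(2\Zb Z-Z\Zb+2)\,.
\end{equation}

Let $\Phi$ be a smooth function on $\Sp$ with values in the Hermitian $N\times N$
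matrices. We call such functions Hermitian and define
$$
\Gamma=\Gamma(\Phi)=(X_1\Phi)^2+(X_2\Phi)^2\,,\qquad F=F(\Phi)=\Delta_b\Phi-\Gamma(\Phi)\,,
$$
$$
m=Z\Phi\,,\qquad g=\Zb m\,,\qquad E=Zm+2m^2\,.
$$
Note that $(Zf)^*=\Zb f^*$ for every matrix function $f$. In particular $m^*=\Zb\Phi$, and
\begin{equation}\label{basic}
\Gamma=2(mm^*+m^*m)\,,\qquad \tr\Gamma=4|m|^2\,,\qquad F+\Gamma=2(g+g^*)\,.
\end{equation}
We begin with the sum of squares identity.

\begin{Lemma}\label{identity}
Put $J=\tr(m^*Zm-mF)$. Then
\begin{equation}\label{sos}
\tfrac14|F|^2+\re\Zb J=2|m|^2+|E|^2+|[m,m^*]|^2-3\re\tr(m\Zb g)
\end{equation}
at every point of $\Sp$. Moreover,
\begin{equation}\label{key}
\int|F(\Phi)|^2\,\geq\,2\int\tr\Gamma(\Phi)\,.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{comm} we have $\Zb Zm=2Zg-Zg^*+2m$. Taking adjoints under the real part of
the trace, we obtain
$$
\re\Zb\tr(m^*Zm)=|Zm|^2+2|m|^2+\re\tr\big(m\,(2\Zb g^*-\Zb g)\big)\,.
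$$
Next, \eqref{basic} and the cyclicity of the trace give
$$
\tr(m\Zb\Gamma)=\tr(g\Gamma)+4\tr\big(m^2(Zm)^*\big)\,,\qquad
\re\tr\big(g(F-\Gamma)\big)=\tfrac14\big(|F|^2-|\Gamma|^2\big)\,.
$$
Therefore
$$
\re\Zb\tr(mF)=\tfrac14\big(|F|^2-|\Gamma|^2\big)
+2\re\tr\big(m(\Zb g+\Zb g^*)\big)-4\re\tr\big(m^2(Zm)^*\big)\,.
$$
We subtract the two formulas and use $\frac14|\Gamma|^2=4|m^2|^2+|[m,m^*]|^2$. This
yields \eqref{sos}.

Let $\Phi_{p,q}$ be the component of $\Phi$ in $\Hpq_{p,q}$. Since $g=\Zb Z\Phi$ and
$g^*=Z\Zb\Phi$, an integration by parts and \eqref{eigen} show that
$$
-\int\tr(m\Zb g)=\int\tr g^2=\sum_{p,q}p(q+1)\,q(p+1)\,\|\Phi_{p,q}\|_2^2\,\geq\,0\,.
$$
Hence \eqref{key} follows by integrating \eqref{sos}.
\end{proof}

\noindent The next step is an a priori estimate, for which we need some standard
subelliptic theory. Let $\mathcal B_r$ denote a ball of radius $r$ in the
Carnot--Carath\'eodory metric of $X_1,X_2$, so that $\sigma(\mathcal B_r)\asymp r^4$. The
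space $BMO$ refers to these balls. Let $S^{k,p}$ consist of the functions whose
derivatives along $X_1,X_2$ up to order $k$ lie in $L^p$. We let $\Delta_b^{-1}$ vanish
on constants.

\begin{itemize}
\item[(a)] For $1<p<\infty$ and $k\geq0$ the operator $\Delta_b^{-1}$ is bounded from
$S^{k,p}$ to $S^{k+2,p}$. We have $S^{1,2}\subset L^4$, $S^{1,3}\subset L^{12}$ and
$S^{1,6}\subset C(\Sp)$, the last embedding being compact, \cite{FS}. Thus $S^{k,6}$,
$k\geq1$, and $S^{k,2}$, $k\geq3$, are algebras.

\item[(b)] By the Poincar\'e inequality \cite{J},
$\|f\|_{BMO}^2\leq c\,\sup r^{-2}\int_{\mathcal B_r}|\nabla f|^2$, the supremum being
over all balls. In particular $\|f\|_{BMO}\leq c\|\nabla f\|_4$.

\item[(c)] The kernel of $(1-\Delta_b)^{-1}$ is a positive multiple of
$|1-\zeta\cdot\bar\eta|^{-1}$, see \cite{FL}. This operator therefore preserves
positivity and maps $L^3$ to $L^\infty$.

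\item[(d)] The Szeg\H{o} projection $\Pi$ onto $\bigoplus_p\Hpq_{p,0}$ and the operator
$K=2T\Delta_b^{-1}$ are Calder\'on--Zygmund operators, \cite{KV,SC}. Hence they are
bounded in $L^2$ with any Muckenhoupt $A_2$ weight, with a norm controlled by the $A_2$
constant, \cite{AV}.
\end{itemize}

\noindent Let $P$ be the orthogonal projection onto $\bigoplus_{p,q\geq1}\Hpq_{p,q}$. It
differs from $1-\Pi-\bar\Pi$ by a rank one operator, so (d) applies to $P$ as well. For
$Q\in\{P,K,KP\}$ and real $\varphi$ with small $BMO$ norm we then have
\begin{equation}\label{conj}
\|e^{\varphi}Qe^{-\varphi}-Q\|_{L^2\to L^2}\,\leq\,c\,\|\varphi\|_{BMO}\,.
\end{equation}
This is the argument of \cite{CRW}. By the John--Nirenberg inequality and (d), the
analytic function $\lambda\mapsto e^{\lambda\varphi}Qe^{-\lambda\varphi}$ is uniformly
bounded for $|\lambda|\leq c'/\|\varphi\|_{BMO}$, and the Schwarz lemma gives \eqref{conj}.

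\begin{Lemma}\label{apriori}
For every $N$ and $\Lambda$, the set of Hermitian functions $\Phi$ with $\int\Phi=0$
and $\|F(\Phi)\|_\infty\leq\Lambda$ is bounded in $S^{2,6}$.
\end{Lemma}

\begin{proof}
We integrate \eqref{sos} against a slowly varying weight, chosen so that the divergence
term controls $|m|^4$. The constants $c$, and those implied by $O(\cdot)$, depend only on
$N$ and $\Lambda$.

\vspace{0.15cm}
\noindent\emph{Step 1: the weight.}
Let $b=\tr\Phi$. Then $\Delta_bb=\tr\Gamma+\tr F$ and $|\nabla b|^2\leq N\tr\Gamma$.
Testing this equation with $\chi^2$, where $\chi$ is a cut-off function, we get
$$
\int\chi^2\tr\Gamma\,\leq\,4N\int|\nabla\chi|^2+c\int\chi^2\,.
$$
Hence $\int_{\mathcal B_r}|\nabla b|^2\leq cr^2$, and $\|b\|_{BMO}\leq c$ by (b). Since
$b$ has mean zero, also $\|b\|_3\leq c$. Now $(1-\Delta_b)b\leq b+c$, so (c) implies
\begin{equation}\label{bupper}
b\leq c\quad\text{on }\Sp\,.
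\end{equation}

Let $\beta$ be a real function, Lipschitz in the Carnot--Carath\'eodory metric, with
$\int\beta=0$ and $\|\nabla\beta\|_4\leq1$. For small $\eps>0$ put
$$
h=\exp(-\eps b+\eps^2\beta)\,,\qquad \|f\|_h^2=\int h|f|^2\,.
$$
Then $\|\ln h\|_{BMO}\leq c\eps$, and $\int h\leq c$ by the John--Nirenberg inequality.
Set
$$
\varrho=|E|+|F|+1\,,\qquad x=\big\||m|^2\big\|_h\,,\qquad y=\|\varrho\|_h\,.
$$
Our aim is to show that $x\leq c$ for a suitable fixed $\eps$.

By \eqref{comm} we have $g=\frac14(1+iK)\Delta_b\Phi$. Using \eqref{conj} and the
definitions of $E$ and $F$, we find
\begin{equation}\label{second}
\|g\|_h+\|Zm\|_h+\|m\|_h\,\leq\,c(x+y)\,.
\end{equation}
The embedding $S^{1,2}\subset L^4$ and H\"older's inequality now give
$$
\|h^{1/2}m\|_4\leq c(x+y)+c\eps^2\big\||\nabla\beta|\,m\big\|_h
\leq c(x+y)+c\eps^2\|h^{1/2}m\|_4\,.
$$
For small $\eps$ the last term can be absorbed, and therefore
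\begin{equation}\label{dweight}
\big\||\nabla\beta|\,m\big\|_h\leq c(x+y)\,,\qquad
\big\||\nabla\ln h|\,m\big\|_h\leq c\eps(x+y)\,.
\end{equation}

\vspace{0.15cm}
\noindent\emph{Step 2: the last term of \eqref{sos}.}
We claim that
\begin{equation}\label{paneitz}
-\re\int h\tr(m\Zb g)\,\geq\,-c\eps^2(x+y)^2\,.
\end{equation}
Let $g_1=Pg$. By \eqref{eigen}, $g$ has no component in $\Hpq_{0,q}$. Thus $g-g_1$ lies
in $\bigoplus_p\Hpq_{p,0}$ and $\Zb g=\Zb g_1$. Integration by parts gives
$$
-\int h\tr(m\Zb g)=\int h\tr g_1^2+\int h\tr\big((g-g_1)g_1\big)+\int(\Zb h)\tr(mg_1)\,.
$$
The operators $P$ and $K$ commute with complex conjugation. So $g_1=k+ik'$ with the
Hermitian functions $k=\frac14P\Delta_b\Phi$ and $k'=KPk$. On $\Hpq_{p,q}$ with
$p,q\geq1$ the modulus of $K$ equals $|p-q|/(2pq+p+q)\leq\frac13$. By \eqref{conj} we
thus have $\|k'\|_h\leq\frac12\|k\|_h$ for small $\eps$, whence
$$
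\re\int h\tr g_1^2=\|k\|_h^2-\|k'\|_h^2\,\geq\,\tfrac35\|g_1\|_h^2\,.
$$
The second integral equals $\int\tr\big(g\,(1-P)hPg_1\big)$. Since $(1-P)P=0$,
\eqref{conj} shows that
$$
h^{-1/2}(1-P)hPh^{-1/2}=\big(h^{-1/2}(1-P)h^{1/2}\big)\big(h^{1/2}Ph^{-1/2}\big)
$$
has norm at most $c\eps$. By \eqref{second} and \eqref{dweight}, the second and the third
integral are therefore bounded by $c\eps(x+y)\|g_1\|_h$. Minimizing over $\|g_1\|_h$ we
obtain \eqref{paneitz}.

\vspace{0.15cm}
\noindent\emph{Step 3: a quartic term.}
Put
$$
\tau=\tr m=Zb\,,\qquad \theta=\tr(m^*m^2)\,,\qquad \omega=|m|^4-|\tr m^2|^2\geq0\,.
$$
We claim that for small $\eps$
\begin{equation}\label{quartic}
\int h\re(\bar\tau\theta)\,\geq\,\tfrac12x^2-cy^2\,.
\end{equation}
Let $H=(g-g^*)/2i$. From \eqref{basic} and the definition of $E$ we have
$$
\Zb m=\tfrac12(mm^*+m^*m)+iH+O(\varrho)\,,\qquad \Zb m^*=-2m^{*2}+O(\varrho)\,.
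$$
It follows that
\begin{align*}
\Zb\tau&=|m|^2+i\tr H+O(\varrho)\,,&
\Zb|m|^2&=-\bar\theta+i\tr(m^*H)+O(\varrho|m|)\,,\\
\Zb\bar\tau&=-2\,\overline{\tr m^2}+O(\varrho)\,,&
\Zb\tr m^2&=2\theta+2i\tr(mH)+O(\varrho|m|)\,.
\end{align*}
With the real function $s=\frac i2\tr\big((\tau m^*-\bar\tau m)H\big)$ this gives
\begin{align}
\re\Zb\big(\tau|m|^2\big)&=|m|^4-\re(\bar\tau\theta)+s+O(\varrho|m|^2)\,,\label{div1}\\
\tfrac12\re\Zb\big(\bar\tau\tr m^2\big)&=-|\tr m^2|^2+\re(\bar\tau\theta)-s
+O(\varrho|m|^2)\,.\label{div2}
\end{align}
We multiply both equations by $h$ and integrate. After an integration by parts, the left
hand sides are $O\big(\eps x(x+y)\big)$ by \eqref{dweight}. The error terms contribute
$O(xy)$. Adding the two equations we thus get
$$
\int h\,\omega\,\leq\,c(\eps x^2+xy)\,.
$$
The matrix $\tau m^*-\bar\tau m$ is a partial trace of $m\otimes m^*-m^*\otimes m$, and
the squared norm of the latter is $2\omega$. Hence $|s|\leq c\,|g|\sqrt\omega$. Now
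\eqref{div1} and \eqref{second} yield
$$
\int h\re(\bar\tau\theta)\,\geq\,x^2-c(\eps x^2+xy)-c(x+y)(\eps x^2+xy)^{1/2}\,,
$$
and \eqref{quartic} follows from Young's inequality.

\vspace{0.15cm}
\noindent\emph{Step 4: the weighted estimate.}
We multiply \eqref{sos} by $h$, integrate and use \eqref{paneitz}. This gives
$$
\tfrac14\|F\|_h^2\,\geq\,\|E\|_h^2+\re\int(\Zb h)J-c\eps^2(x+y)^2\,.
$$
Here $J=-2\theta+O(\varrho|m|)$ and $\Zb h=h(-\eps\bar\tau+\eps^2\Zb\beta)$. By
\eqref{dweight} and \eqref{quartic},
$$
\re\int(\Zb h)J\,\geq\,\eps x^2-c\eps y^2-c\eps xy-c\eps^2(x+y)^2\,.
$$
Finally, $\|F\|_h\leq c$ and $y^2\leq2\|E\|_h^2+c$. If $\eps$ is small enough, depending
only on $N$ and $\Lambda$, these inequalities imply $\eps x^2\leq c$. We fix such an
$\eps$. In view of \eqref{bupper} we have proved that
\begin{equation}\label{morrey}
\int e^{\eps^2\beta}|m|^4\,\leq\,c
\end{equation}
for all admissible $\beta$.

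\vspace{0.15cm}
\noindent\emph{Step 5: higher integrability.}
The choice $\beta=0$ gives $\|m\|_4\leq c$. Next let $d$ be the distance to the center of
a small ball $\mathcal B_r$, let $\ell=\ln(1/r)$, and take for $\beta$ a fixed small
multiple of $\ell^{-1/4}\min\{\ln(1/d),\ell\}$, minus its mean. This function is
admissible, and on $\mathcal B_r$ it is of order $\ell^{3/4}$. So \eqref{morrey} shows
that $\|m\|_{L^4(\mathcal B_r)}\leq\eta(r)$, where $\eta(r)\to0$ as $r\to0$, uniformly in
$\Phi$ and in the center.

Choose balls of radius $r$ with bounded overlap whose concentric halves cover $\Sp$.
Let $\chi_j$ be cut-off functions supported in these balls and equal to one on the
halves. H\"older's inequality and the embedding $S^{1,3}\subset L^{12}$ give
$$
\int|m|^6\,\leq\,\eta(r)^3\sum_j\|\chi_jm\|_{12}^3\,\leq\,
c\,\eta(r)^3\|\Phi\|_{S^{2,3}}^3+c_r\,.
$$
On the other hand, $\|\Phi\|_{S^{2,3}}\leq c\|F+\Gamma\|_3\leq c+c\|m\|_6^2$ by (a).
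Taking $r$ small we conclude that $\Phi$ is bounded in $S^{2,3}$. Then $m$ is bounded in
$L^{12}$ and $\Delta_b\Phi$ is bounded in $L^6$. Another application of (a) finishes the
proof.
\end{proof}

\noindent We can now solve the matrix Riccati equation.

\begin{Lemma}\label{existence}
Let $R$ be a Hermitian function with $\int R=1$. Then there exist a Hermitian function
$\Phi$ and a constant complex $N\times N$ matrix $B$ such that
\begin{equation}\label{riccati}
1+F(\Phi)=B^*RB\,.
\end{equation}
\end{Lemma}

\begin{proof}
For $\lambda\in[0,1]$ consider the equation
\begin{equation}\label{homotopy}
1+\Delta_b\Psi-\lambda\Gamma(\Psi)=B^*RB\,,\qquad \int\Psi=0\,.
\end{equation}
Let $\mathcal X$ be the real Hilbert space of mean zero functions in $S^{4,2}$ with
Hermitian values, normed by $\|\Delta_b^2\Psi\|_2$. Then \eqref{homotopy} says that
$(\Psi,B)\in\mathcal X\times\C^{N\times N}$ is a zero of
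$$
f_\lambda(\Psi,B)=\Big(\Psi-\Delta_b^{-1}\big(\lambda\Gamma(\Psi)+B^*RB\big),\ \
\lambda\int\Gamma(\Psi)+B^*B-1\Big)\,.
$$
By (a), the term with $\Delta_b^{-1}$ is a continuous map into $S^{5,2}$ which is bounded
on bounded sets. It is therefore compact as a map into $\mathcal X$. Repeated use of (a)
also shows that all zeros are smooth. The group $U(N)$ acts by
$(\Psi,B)\mapsto(G^*\Psi G,BG)$, and $f_\lambda$ is equivariant if $G$ acts on the target
by conjugation. Let $\mathcal Z$ be the set of all triples $(\lambda,\Psi,B)$ with
$f_\lambda(\Psi,B)=0$.

\vspace{0.15cm}
\emph{The set $\mathcal Z$ is compact.} On $\mathcal Z$ we have $B^*B\leq1$. The function
$\Phi=\lambda\Psi$ satisfies $F(\Phi)=\lambda(B^*RB-1)$, so it is bounded in $S^{2,6}$ by
Lemma \ref{apriori}. Moreover $\int\tr\Gamma(\Phi)\leq\lambda N$. Since
$S^{1,6}\subset C(\Sp)$ is compact, $\|\nabla\Phi\|_\infty\to0$ as $\lambda\to0$, uniformly
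on $\mathcal Z$. From \eqref{homotopy} we get
$$
\|\Psi\|_{S^{2,6}}\,\leq\,c\,\|\nabla\Phi\|_\infty\|\nabla\Psi\|_6+c\,,
$$
which bounds $\Psi$ in $S^{2,6}$ for small $\lambda$. For the remaining $\lambda$ we use
$\Psi=\Phi/\lambda$. By (a) and \eqref{homotopy}, $\Psi$ is then bounded in $S^{5,6}$, and
compactness follows.

\vspace{0.15cm}
\emph{The action on $\mathcal Z$ is free.} A pair $(\Psi,B)$ has a non-trivial stabilizer
exactly when there is a non-zero orthogonal projection $e$ in $\C^N$ which commutes with
all values of $\Psi$ and satisfies $Be=0$. Indeed, if $G\neq1$ fixes the pair, one takes
for $e$ the projection onto the range of $G-1$; conversely, one takes $G=1-2e$. The set
of such pairs is closed, because the projections form a compact set.

Suppose that this happens at a point of $\mathcal Z$, and let $N'$ be the rank of $e$. The
restriction $\Psi'$ of $\Psi$ to the range of $e$ solves
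$1+\Delta_b\Psi'-\lambda\Gamma(\Psi')=0$. Integration shows that $\lambda>0$ and that
$\Phi'=\lambda\Psi'$ satisfies $\int\tr\Gamma(\Phi')=\lambda N'$. Since $F(\Phi')=-\lambda$,
inequality \eqref{key} gives $\lambda^2N'\geq2\lambda N'$. This is impossible for
$0<\lambda\leq1$.

\vspace{0.15cm}
\emph{A parity count.} Let $P_k$ be the projection onto the spherical harmonics of degree
at most $k$. Define $f_\lambda^k$ on $P_k\mathcal X\times\C^{N\times N}$ by replacing
$\Delta_b^{-1}$ with $P_k\Delta_b^{-1}$. Fix an open ball $\mathcal O$ about the origin of
$\mathcal X\times\C^{N\times N}$ such that $\mathcal Z\subset[0,1]\times\mathcal O$. By the
compactness of the nonlinear term, any sequence of zeros of the maps $f^k_{\lambda_k}$ in
$\overline{\mathcal O}$, $k\to\infty$, has a subsequence which converges to a point of
$\mathcal Z$. For large $k$ these zeros therefore avoid $\pd\mathcal O$ and have trivial
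stabilizers.

Let $\mathcal M_k$ be the quotient by $U(N)$ of the set of points of
$\mathcal O\cap(P_k\mathcal X\times\C^{N\times N})$ with trivial stabilizer. This is a
manifold of real dimension $\dim P_k\mathcal X+N^2$. The maps $f^k_\lambda$ define smooth
sections of the associated vector bundle over $\mathcal M_k$, whose fiber is the product
of $P_k\mathcal X$ and the space of Hermitian matrices. The rank of this bundle equals
$\dim\mathcal M_k$, and the zero set in $[0,1]\times\mathcal M_k$ is compact.

For $\lambda=0$ the zeros are given by $B\in U(N)$ and $\Psi=P_k\Delta_b^{-1}(B^*RB)$. They
lie in $\mathcal O$, because $P_k$ is a contraction, and they form a single orbit. The
derivative of $f^k_0$ is surjective there. So the section has exactly one zero at
$\lambda=0$, and this zero is transversal. The number of zeros modulo two is invariant
under homotopies with compact zero set, see \cite[Chap.~5]{H}. Hence $f^k_1$ has a zero
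in $\mathcal O$. Letting $k\to\infty$ we obtain a solution of \eqref{homotopy} with
$\lambda=1$, which is \eqref{riccati}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $U$ be the $n\times N$ matrix function whose columns form an $L^2$-orthonormal basis
of the given subspace. Apply Lemma \ref{existence} with $R=U^*U$ and put
$$
v=UB\,,\qquad W=v^*v=1+F(\Phi)\,.
$$
Since $\int\tr F=-\int\tr\Gamma$, inequality \eqref{key} gives
\begin{equation}\label{lower}
\|W\|_2^2=N-2\int\tr\Gamma+\int|F|^2\,\geq\,N\,.
\end{equation}
Write $D_a=X_a+iA_a$ and $M_a=X_a\Phi$. As $A_a$ and $M_a$ are Hermitian, we have
$2\re\tr(M_av^*D_av)=\tr(M_aX_aW)$. Consequently
$$
0\,\leq\,\sum_a\int|D_av+vM_a|^2=\sum_a\int|D_av|^2-\int\tr(WF)\,.
$$
The columns of $v$ belong to the given subspace. Summing \eqref{nonpos} over these
columns we arrive at
$$
\|W\|_2^2=\int\tr\big(W(1+F)\big)\leq\int\Big(\sum_a|D_av|^2+|v|^2\Big)
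\leq\int\tr(Vvv^*)\leq\|V\|_2\|W\|_2\,,
$$
where we used $|vv^*|=|v^*v|$. Together with \eqref{lower} this shows that
$\|V\|_2^2\geq N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the Cayley transform
$$
\zeta(z,t)=\frac{(2z,\,1-w)}{1+w}\,,\qquad w=|z|^2-it\,,
$$
which is a CR diffeomorphism of $\He$ onto $\Sp$ minus a point, see \cite{JL,FL}. With
$u$ from \eqref{bubble}, it maps $(Y_1,Y_2)$ to $2u$ times an orthogonal transform of
$(X_1,X_2)$, and $d\sigma=4\pi^{-2}u^4\,d\xi$. Given a finite-dimensional space of test
functions, we may set $A=0$ outside their supports. We transport $A$ as a horizontal
one-form to a field $\tilde A$ on $\Sp$, and write $\psi=u\,f\circ\zeta$ and
$V=4u^2\,\tilde V\circ\zeta$. An integration by parts and \eqref{bubble} give
\begin{equation}\label{cayley}
q_{A,V}[\psi]=\pi^2\int_\Sp\Big(\sum_a|(X_a+i\tilde A_a)f|^2+|f|^2
-\langle f,\tilde Vf\rangle\Big)d\sigma\,.
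\end{equation}
Moreover $\int_\He\tr V^2\,d\xi=4\pi^2\int_\Sp\tr\tilde V^2\,d\sigma$. So \eqref{sharp}
follows from Theorem \ref{sphere}. Optimality was shown in Remark \ref{rem1}.
\end{proof}

\begin{Remark}
The proof depends on the conformal symmetry of the problem and on the fact that the
critical norm of $V$ is quadratic. It does not decide the Lieb--Thirring conjecture for
eigenvalue sums in $\R^2$ or $\R^3$.
\end{Remark}

\section{Application}\label{applications}

In this section we consider Schr\"odinger operators with Dirichlet conditions on a simply
connected domain $\Omega\subsetneq\R^2$. Let $\delta(x)$ be the distance from $x$ to
$\pd\Omega$. Let $r(x)$ be the conformal radius, that is,
$r=2\,\mathrm{Im}\,\varphi/|\varphi'|$ for a conformal map $\varphi$ of $\Omega$ onto the
upper half-plane. As before, $A=(A_1,A_2)\in L^2_{loc}$ and $0\leq V\in L^2_{loc}$ take
values in the Hermitian $n\times n$ matrices. The counting functions below refer to the
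quadratic forms on $C_0^\infty(\Omega,\C^n)$.

\begin{Theorem}\label{planar}
For every simply connected domain $\Omega\subsetneq\R^2$,
\begin{equation}\label{conformal}
\NN\Big(-(\nabla+iA)^2-\frac1{r^2}-V\Big)\,\leq\,\frac1\pi\int_\Omega r^2\,\tr V^2\,dx\,.
\end{equation}
If $\Omega$ is convex, then also
\begin{equation}\label{convex}
\NN\Big(-(\nabla+iA)^2-\frac1{4\delta^2}-V\Big)\,\leq\,\frac4\pi\int_\Omega
\delta^2\,\tr V^2\,dx\,.
\end{equation}
Both constants are optimal for each such $\Omega$, already for $n=1$ and $A=0$.
\end{Theorem}

\begin{Remark}
The terms $1/r^2$ and $1/(4\delta^2)$ are the critical Hardy weights. In invariant form,
\eqref{conformal} says that on the hyperbolic plane of curvature $-1$ the number of
eigenvalues of $-\Delta-V$ below the threshold $\frac14$ is at most
$\frac4\pi\int V^2\,d\mathrm{vol}$. The link between the Heisenberg group and the
hyperbolic plane was used for a single function in \cite{B}. On convex domains in
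dimension $d\geq3$, CLR bounds with the Hardy term and with non-sharp constants were
obtained in \cite{FLo}.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{planar}]
Both sides of \eqref{conformal} are conformally invariant if $A$ is transformed as a
one-form and $V$ as a density. We may therefore assume that $\Omega=\{(t,s):s>0\}$, where
$r=2s$. Consider the map $(z,t)\mapsto(t,|z|^2)$ from $\He$ to $\overline\Omega$. It sends
$d\xi$ to $\pi\,dt\,ds$, and it sends $(Y_1,Y_2)$ to $2\sqrt s$ times an orthogonal
transform of $(\pd_t,\pd_s)$. For $f\in C_0^\infty(\Omega,\C^n)$ put
$$
\psi(z,t)=s^{-1/2}f(t,s)\,,\qquad \hat V(z,t)=4s\,V(t,s)\,,\qquad s=|z|^2\,.
$$
Let $\hat A$ be the pull-back of $A$, cut off outside the supports of the finitely many
test functions under consideration. An integration by parts in $s$ gives
$$
q_{\hat A,\hat V}[\psi]=4\pi\int_\Omega\Big(|(\nabla+iA)f|^2-\frac{|f|^2}{4s^2}
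-\langle f,Vf\rangle\Big)dt\,ds\,,
$$
while
$$
\int_\He\tr\hat V^2\,d\xi=4\pi\int_\Omega r^2\,\tr V^2\,dt\,ds\,.
$$
Hence \eqref{conformal} follows from Theorem \ref{main}.

The function $u$ in \eqref{bubble} depends only on $t$ and $s$. By means of a cut-off at
infinity and a logarithmic cut-off at $s=0$, it can be approximated in the energy norm by
test functions $\psi$ of the above form. Remark \ref{rem1} thus shows that
\eqref{conformal} is sharp in the half-plane, even for smooth compactly supported $V$. By
conformal invariance it is sharp in every $\Omega$.

Now let $\Omega$ be convex. Comparing $\Omega$ with a supporting half-plane at the
boundary point nearest to $x$, we get $r(x)\leq2\delta(x)$ from the Schwarz lemma. So
\eqref{convex} is a consequence of \eqref{conformal}. To see that it is sharp, we dilate
$\Omega$ about a boundary point at which it is touched by an interior disc. The dilated
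domains exhaust a half-plane, and their distance functions converge locally uniformly to
that of the half-plane, where \eqref{convex} coincides with \eqref{conformal}. Since
\eqref{convex} is invariant under dilations, the compactly supported examples just
constructed show that the constant $4/\pi$ cannot be lowered.
\end{proof}

\end{document}
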